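\documentclass[envcountsect,envcountsame,runningheads]{llncs}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newenvironment{proofof}[1]{\bigskip\noindent{\bf Proof of #1:}}{\qed\par\vskip 4mm\par}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\DD{\mathcal{D}}
\def\one{\mathbf{1}}
\newcommand{\cl}{\mathop{\mathrm{cl}}}
\newcommand{\NP}{{\sf NP}}

\begin{document}

\title{\bf Standard and Shifted Optimization\\ Beyond Total Unimodularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Optimization Beyond Total Unimodularity}
\institute{}
\maketitle

\begin{abstract}
An integer matrix of full column rank is {\em strictly $\Delta$-modular} if all its nonzero maximal minors have absolute value $\Delta$. These matrices are a basic test case for the conjecture that bounded subdeterminants make integer programming tractable. Optimization over them was known to be tractable only for $\Delta\le2$, even with small costs, and feasibility only for $\Delta\le4$. We treat every fixed prime power $\Delta$. Feasibility is decided in randomized polynomial time, an optimal solution is found in randomized pseudo-polynomial time, and arbitrary costs admit a randomized fully polynomial approximation scheme. These results follow from an algorithm that minimizes a separable convex function over a totally unimodular system, subject to an arbitrary separable constraint in a fixed abelian $p$-group. The same algorithm solves shifted combinatorial optimization over totally unimodular systems under a congruence on the shift.
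\end{abstract}

\section{Introduction}

Much of what can be solved efficiently in discrete optimization goes back to one easy case of the following problem.

\vskip.2cm\noindent{\bf (Standard) Integer Programming.}
Given $A\in\Z^{m\times n}$ of rank $n$, $b\in\Z^m$ and $c\in\Z^n$, solve
\begin{equation}\label{IP}
\min\{cx\mid Ax\le b,\ x\in\Z^n\}\ .
\end{equation}
The easy case is that of a totally unimodular matrix, and it supports nonlinear problems as well. For $S\subseteq\{0,1\}^n$, write $S^r$ for the set of $n\times r$ matrices with columns in $S$. The {\em shift} $\overline x$ of such a matrix $x$ is obtained by sorting every row in nonincreasing order. A matrix equal to its shift is {\em shifted}.

\vskip.2cm\noindent{\bf Shifted Combinatorial Optimization.}
For a set $S$ as above and a profit matrix $c\in\Z^{n\times r}$, solve
\begin{equation}\label{SCO}
\max\{c\,\overline x\mid x\in S^r\}\ ,
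\end{equation}
where $c\,\overline x=\sum_{i,j}c_i^j\,\overline x_i^j$.
Kaibel, Onn and Sarrabezolles~\cite{KOS} solved \eqref{SCO} in polynomial time when $c$ is shifted and $S$ is given by a totally unimodular system; see also~\cite{LO}. Gajarsk\'y, Hlin\v en\'y, Kouteck\'y and Onn~\cite{GHKO} explained this by a reduction to separable convex minimization over decomposable polyhedra, and asked what other sets can be handled in this way. Just beyond total unimodularity, however, even the standard problem is poorly understood.

A central conjecture of the area says that \eqref{IP} is polynomial time solvable whenever the $n\times n$ minors of $A$ are bounded in absolute value by a constant $\Delta$. Artmann, Weismantel and Zenklusen~\cite{AWZ} proved it for $\Delta=2$. For larger $\Delta$, results are known under additional structure, such as two nonzero entries per row~\cite{FJWY} or closeness to the transpose of a network matrix~\cite{AFJ}; see also~\cite{McF}. The main case studied without such structure is that of a {\em strictly $\Delta$-modular} matrix, whose $n\times n$ minors all lie in $\{0,\pm\Delta\}$. A change of coordinates turns this case into a totally unimodular system with one linear constraint in a group of order $\Delta$. We study a nonlinear version of the latter problem.

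\vskip.2cm\noindent{\bf Group-Constrained Unimodular Optimization.}
Fix a finite abelian group $\Gamma$. We are given a totally unimodular matrix $A$ with $n$ columns, integer vectors $b,\ell,u$, and $g\in\Gamma$. For each $i$ we are also given the tables of a convex function $f_i\colon\{\ell_i,\dots,u_i\}\to\{0,\dots,W\}$ and of an arbitrary function $\rho_i\colon\{\ell_i,\dots,u_i\}\to\Gamma$. Solve
\begin{equation}\label{GU}
\min\Big\{\sum_i f_i(x_i)\ \Big|\ Ax=b,\ \ell\le x\le u,\ x\in\Z^n,\ \sum_i\rho_i(x_i)=g\Big\}\ .
\end{equation}

For linear $\rho_i$, N\"agele, Santiago and Zenklusen~\cite{NSaZ} gave a randomized feasibility algorithm for $|\Gamma|=3$. Together with N\"obel~\cite{NNSZ} they extended it to $|\Gamma|=4$. They also solved the optimization problem for network matrices with unary costs, and for their transposes with a prime power modulus~\cite{NSaZ}. By Seymour's theorem~\cite{Sey}, these are essentially the pieces from which all totally unimodular matrices are built. The difficulty lies in putting the pieces together. To our knowledge, feasibility of strictly $\Delta$-modular programs was open for every $\Delta\ge5$, and optimization was open for every $\Delta\ge3$, even with unary costs.

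\vskip.2cm\noindent{\bf Main results and paper organization.}
We put the pieces together for all groups of prime power order. After the preliminaries in Section~\ref{sec:prelim}, we prove the following in Sections~\ref{sec:main} and~\ref{sec:block}.
\begin{itemize}
\item{\bf(Theorem~\ref{thm:main}) } For every fixed abelian $p$-group $\Gamma$, problem \eqref{GU} is solvable in randomized time polynomial in the input length and $W$.
\end{itemize}
Section~\ref{sec:app} draws the consequences for the two problems we started with.
\begin{itemize}
\item{\bf(Theorem~\ref{thm:delta}) } For every fixed prime power $\Delta$, strictly $\Delta$-modular integer programs admit randomized algorithms for (a) feasibility in polynomial time, (b) optimization in pseudo-polynomial time, and (c) fully polynomial approximation with arbitrary costs.
\item{\bf(Theorem~\ref{thm:sco}, Proposition~\ref{prop:hard}) } The shifted problem over a totally unimodular system, with $c$ shifted and unary, remains tractable under any congruence on $\overline x$ modulo a fixed prime power. If each column of $x$ must satisfy a congruence instead, then it is \NP-hard for $r=2$ and modulus $2$.
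\end{itemize}
We do not settle the conjecture itself. Our algorithms are randomized, exact optimization needs small costs, and $\Delta$ must be a prime power.

The proof summarizes each part of Seymour's decomposition by two functions of its interface, namely the cost and the group value of its cheapest solution. The second function is nonlinear, so the part cannot be replaced by a few ordinary variables. We keep this function as it is. In a $p$-group the resulting constraint has bounded degree over $\F_p$, and we show that both kinds of pieces can be solved under any constraint of bounded degree. The cost function is submodular, and we realize it by an explicit flow network.

\section{Preliminaries}\label{sec:prelim}

Throughout, $\Gamma$ is a fixed abelian group whose order $q$ is a power of the prime $p$. The degree of a polynomial time bound may depend on $q$. Our randomized algorithms output only feasible solutions, and their failure probability can be made exponentially small by repetition. We write $\one_Z$ for the indicator vector of a set $Z$, and $\one_e$ for a unit vector.

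A vector $y$ {\em conforms} to $x$ if $x_ey_e\ge0$ and $|y_e|\le|x_e|$ for all $e$. A sum is {\em conformal} if every term conforms to the total. A lattice $L\subseteq\Z^E$ is {\em regular} if each of its vectors is a conformal sum of $\{0,\pm1\}$-vectors of $L$. A {\em circuit} of $L$ is a nonzero $\{0,\pm1\}$-vector of $L$ with inclusion-minimal support. We use the following classical facts of Tutte and Camion, see~\cite{Tut,Oxl}.
\begin{enumerate}
\item[(R1)] The regular lattices are exactly the integer kernels of totally unimodular matrices. Every vector of a regular lattice is a conformal sum of circuits.
\item[(R2)] The supports of the circuits of $L$ are the circuits of a regular matroid $M(L)$. Its {\em cycles} (disjoint unions of circuits) are exactly the supports of the $\{0,\pm1\}$-vectors of $L$. They are also exactly the sets $\{e\mid x_e\text{ odd}\}$ for $x\in L$.
\item[(R3)] Two regular lattices with the same matroid differ by sign changes of coordinates, which can be found in polynomial time.
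\end{enumerate}
A graphic matroid is represented by the integer circulations of a digraph. A cographic matroid is represented by the {\em tensions} of a digraph, that is, by the vectors $y_{uv}=\pi(v)-\pi(u)$ for integer {\em potentials} $\pi$. A function $\Phi$ on a sublattice of $(\Z^V,\wedge,\vee)$ is {\em submodular} if $\Phi(\pi)+\Phi(\pi')\ge\Phi(\pi\wedge\pi')+\Phi(\pi\vee\pi')$.

Any $q$ elements of $\Gamma$ contain a nonempty subfamily with sum zero, because two prefix sums agree. Hence:
\begin{enumerate}
\item[(Z)] Every finite family in $\Gamma$ has a subfamily of fewer than $q$ members with the same sum.
\end{enumerate}
The assumption that $q$ is a prime power is used only in the next lemma. It is the group algebra argument of Olson~\cite{Ols}.

\begin{lemma}\label{lem:degree}
Let $h\in\Gamma$. Let $Q\colon\Gamma^k\to\F_p$ be $1$ when $\sigma_1+\dots+\sigma_k=h$, and $0$ otherwise. Then $Q=\sum_{J\subseteq[k],\,|J|<q}Q_J$, where $Q_J$ is an explicit function of $(\sigma_j)_{j\in J}$.
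\end{lemma}
\begin{proof}
In the group algebra $\F_p[\Gamma]$, the elements $[\gamma]-1$ span an ideal $I$ of dimension $q-1$. They commute and satisfy $([\gamma]-1)^q=0$, so $I$ is nilpotent. Its powers decrease strictly until they vanish, and thus $I^q=0$. Therefore
\[
[\sigma_1+\dots+\sigma_k]=\prod_j\big(1+([\sigma_j]-1)\big)=\sum_{|J|<q}\ \prod_{j\in J}([\sigma_j]-1)\ .
\]
Now take the coefficient of $[h]$.\qed
\end{proof}

\section{Unimodular Systems with a Group Constraint}\label{sec:main}

\begin{theorem}\label{thm:main}
For every fixed finite abelian $p$-group $\Gamma$, a randomized algorithm solves \eqref{GU} in time polynomial in the input length and $W$.
\end{theorem}

The proof has three steps. We first write the integer kernel of $A$ as a tree of basic blocks. We then reduce \eqref{GU}, by dynamic programming over the tree, to a nonlinear problem on one block. That problem is solved in Section~\ref{sec:block}.

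\subsection{Decomposing the lattice}

\begin{definition}[Assembly]\rm
An {\em assembly} is a tree with a regular lattice $L_t\subseteq\Z^{E_t}$, called a {\em block}, at every node $t$. Nonadjacent nodes have disjoint sets $E_t$. For adjacent $s,t$, the {\em joint} $Z=E_s\cap E_t$ has $0$, $1$ or $3$ elements. In the last case it is a {\em triple joint}, and we require $\one_Z\in L_s$ and $\one_Z\in L_t$.

Let $E$ be the set of elements lying in exactly one $E_t$. A {\em lift} of $x\in\Z^E$ is an extension of $x$ to $\bigcup_tE_t$ whose restriction to each $E_t$ lies in $L_t$. The {\em sum} of the assembly is the lattice of vectors that have a lift.
\end{definition}

No element lies in three of the sets $E_t$, so the joints are pairwise disjoint. We call the restriction of a vector to a joint its {\em trace}.

\begin{lemma}\label{lem:trace}
Let $L$ be regular, let $Z=\{e,e',e''\}$, and suppose $\one_Z\in L$. Then no circuit $C$ of $L$ has $(C_e,C_{e'},C_{e''})=(1,-1,0)$.
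\end{lemma}
\begin{proof}
The vector $C+\one_Z$ would have entries $(2,0,1)$ on $Z$. In its conformal decomposition, two circuits contain $e$ and only one contains $e''$. So the support of one of them lies in the support of $C$ and misses $e'$. This contradicts minimality.\qed
\end{proof}

\begin{lemma}\label{lem:glue}
The sum $L$ of an assembly is regular, and every circuit of $L$ has a $\{0,\pm1\}$-valued lift. The cycles of $M(L)$ are the sets $E\cap\bigcup_tC_t$, where the $C_t$ are cycles of the matroids $M(L_t)$ that agree on the joints.
\end{lemma}
\begin{proof}
We use induction on the tree. Deleting an edge with joint $Z$ leaves two assemblies, with sums $L'$ and $L''$. If $|Z|=3$, both contain $\one_Z$.

Let $x\in L$ come from $x'\in L'$ and $x''\in L''$ with equal traces on $Z$. If $|Z|=3$, subtract the same multiple of $\one_Z$ from both, so that the trace becomes $\alpha\one_e-\beta\one_{e'}$ with $\alpha,\beta\ge0$. By Lemma~\ref{lem:trace}, a conformal decomposition of $x'$ has $\alpha$ circuits of trace $\one_e$ and $\beta$ circuits of trace $-\one_{e'}$, and the others have trace zero. The same holds for $x''$. Pair the circuits of equal nonzero trace, and pair the others with the zero vector. For $|Z|\le1$ such a pairing is immediate.

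This writes $x$ as a conformal sum of $\{0,\pm1\}$-vectors of $L$ that have $\{0,\pm1\}$-valued lifts. So $L$ is regular. If $x$ is a circuit, then it equals the only nonzero term.

By (R2), the odd entries of a lift show that each cycle of $M(L)$ has the stated form. Conversely, take cycles of $M(L')$ and $M(L'')$ that agree on $Z$. After replacing both by their symmetric differences with $Z$ if necessary, they meet $Z$ in at most one element. They are supports of $\{0,\pm1\}$-vectors, whose traces agree after possibly negating one vector. Together these vectors give a vector of $L$ with the required support.\qed
\end{proof}

We need Seymour's theorem in the tree form due to Dinitz and Kortsarz~\cite{DK}; see also its statement in~\cite{FGLS}.

\begin{proposition}[\cite{Sey,DK}]\label{prop:DK}
Given a totally unimodular representation of a matroid $M$, one can compute in polynomial time a tree with a matroid $M_t$ at every node such that:
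\begin{enumerate}
\item each $M_t$ is graphic, cographic, or obtained from $R_{10}$ by deleting elements and adding parallel elements;
\item nonadjacent matroids are disjoint, and adjacent ones share nothing, one element, or a three-element circuit of both;
\item the elements of $M$ are those in exactly one $M_t$, and its cycles are the sets $E(M)\cap\bigcup_tC_t$, where the $C_t$ are cycles of the $M_t$ that agree on shared elements.
\end{enumerate}
\end{proposition}

Call a block {\em basic} if $\one_Z$ is a circuit of it for each of its triple joints $Z$, and it is of one of the following kinds.
\begin{itemize}
\item A {\em graphic block} is the lattice of circulations of a digraph. Its triple joints are thus directed triangles.
\item A {\em cographic block} is the lattice of tensions of a connected digraph in which each triple joint is a {\em star}, the set of all arcs at one vertex. These arcs then all enter that vertex or all leave it.
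\item A {\em small block} is the integer kernel of a totally unimodular matrix with at most five rows, and it has no triple joints.
\end{itemize}
The reduction to stars in the next proof follows an idea of Aprile and Fiorini~\cite{AF}.

\begin{lemma}\label{lem:basic}
For a totally unimodular matrix $A$, one can compute in polynomial time an assembly of basic blocks whose sum is the integer kernel of $A$.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:DK} and represent each $M_t$ by a regular lattice. Its triple joints $Z$ are disjoint circuits, so we can choose signs making every $\one_Z$ a circuit. By Lemma~\ref{lem:glue} and (R3), the sum is the kernel of $A$ after further sign changes outside the joints. Blocks derived from $R_{10}$ are small, since $R_{10}$ has rank $5$ and no three-element circuit. By (R3), every other block consists of the circulations or of the tensions of a connected digraph.

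It remains to treat a lattice of tensions of a digraph $D$ with a triple joint $Z$ that is not a star. This joint is a minimal cut $\delta(U)$.

First we move every other triple joint $Z'=\delta(U')$ to one side of this cut. If $Z'$ has arcs on both sides, then by symmetry we may assume that exactly one of its arcs $e'$ lies inside $U$. The cuts $\delta(U\cap U')$ and $\delta(U\setminus U')$ each consist of $e'$ and some arcs of $Z$, and they divide $Z$ between them. No arc of $Z$ or $Z'$ is a bridge. Hence one of these cuts is a minimal cut $\{e,e'\}$ with $e\in Z$, so $e$ and $e'$ are parallel in the cographic matroid. Contract $e'$, and insert it again outside $U$ by subdividing $e$. The matroid is unchanged, and by (R3) so is the lattice under a suitable orientation. Joints that were stars remain stars.

Now name the sides so that the arcs of $Z$ enter $U$. Let $D_1$ and $D_2$ arise from $D$ by contracting $U$ and its complement, respectively. Let $Z_1,Z_2$ be their copies of $Z$, which are stars. Replace the block by a path of three blocks: the tensions of $D_1$, the lattice
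\[
\{(y,y^1,y^2)\in\Z^{Z}\times\Z^{Z_1}\times\Z^{Z_2}\mid y-y^1-y^2\in\Z\cdot(1,1,1)\}\ ,
\]
and the tensions of $D_2$. The middle block is graphic: it is a directed triangle together with two reversed copies. Attach every old neighbor to the block containing its joint.

A potential on $D$ gives potentials on $D_1$ and $D_2$, zero at the contracted vertices, with $y=y^1+y^2$. Conversely, potentials on $D_1$ and $D_2$ combine to one on $D$, and adding a constant on $U$ adds any multiple of $(1,1,1)$ to $y$. So the sum is unchanged. This step removes one triple joint that is not a star and creates none, and we repeat it.\qed
\end{proof}

\subsection{Reducing to one block}

\noindent{\bf Block problem.}
We are given a basic block $L_t$, an integer $K\ge1$ and $h\in\Gamma$. The {\em parts} of $E_t$ are its joints and its remaining single elements. On some parts the values are prescribed. Every other part $P$ is {\em free}, and has an integer-valued function $\varphi_P$ and a $\Gamma$-valued function $\sigma_P$ of the coordinates in $P$.
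\begin{itemize}
\item If $P$ is empty, both functions are constants.
\item If $|P|=1$, both are defined on an interval within $[-K,K]$, and $\varphi_P$ is convex.
\item If $|P|=3$, both are defined on $\Z^P$ and are invariant under adding $\one_P$. Moreover, for all $a\in\Z^P$ and distinct $e,e'\in P$,
\begin{equation}\label{rhombus}
\varphi_P(a+\one_e)+\varphi_P(a+\one_{e'})\ \ge\ \varphi_P(a)+\varphi_P(a+\one_e+\one_{e'})\ .
\end{equation}
\end{itemize}
A vector $y\in L_t$ is {\em feasible} if it takes the prescribed values, respects the intervals, and satisfies $\sum_P\sigma_P(y|_P)=h$. Its {\em value} is $\sum_P\varphi_P(y|_P)$. Both sums run over the free parts. If some feasible vector lies in $[-K,K]^{E_t}$, we must output a feasible vector whose value is at most that of every feasible vector in this box. The output need not lie in the box.

\begin{proposition}\label{prop:block}
The block problem is solvable in randomized time polynomial in its size, in $K$, and in the largest $|\varphi_P(a)|$ with $\|a\|_\infty\le6K$.
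\end{proposition}

We prove this in Section~\ref{sec:block}, and first derive the theorem from it.

\begin{proofof}{Theorem~\ref{thm:main}}
Use linear programming to find an integer solution of $Ax=b$, $\ell\le x\le u$. If there is none, the problem is infeasible. Otherwise translate, so that $b=0$ and $\ell\le0\le u$. Put
\[
K=1+\sum_i(u_i-\ell_i)\ ,\qquad \Lambda=nW+1\ .
\]
Since the functions are given by tables, $K$ is polynomial in the input length.

Root the assembly of Lemma~\ref{lem:basic}. For a node $t$, let $Z_t$ be the joint with its parent, taken to be empty at the root. Let $L^t$ be the sum of the subtree at $t$. Its coordinates are $Z_t$ and some of the original variables. A {\em partial solution at $t$} is a vector of $L^t$ that obeys the bounds on these variables. Its {\em cost} and its {\em residue} are the sums of the $f_i$ and of the $\rho_i$ over them, and its trace is taken on $Z_t$. Every cost lies in $[0,\Lambda)$.

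\smallskip\noindent{\em Default solutions.}
For $a\in\Z^{Z_t}$ define
\[
\varphi_t(a)=\min\big\{\mathrm{cost}(x)+\Lambda\,\|a-x|_{Z_t}\|_1\ \big|\ x\text{ a partial solution at }t\big\}\ .
\]
The zero vector shows that $\varphi_t(a)\le\Lambda(1+\|a\|_1)$. Write the trace of $x$ as $a+a'$ and regard both $a$ and $a'$ as coordinates. This duplicates columns of a totally unimodular matrix, so it gives a regular lattice $\widehat L^t$. The objective is a separable convex function of the coordinates other than $a$. Hence linear programming computes $\varphi_t(a)$ and an integer minimizer in polynomial time.

Fix one minimizer, call it the {\em default} for $a$, and let $\sigma_t(a)$ be its residue. If $\varphi_t(a)<\Lambda$, the default has trace exactly $a$. If $|Z_t|=3$, then $\one_{Z_t}\in L^t$, and we choose the defaults compatibly with adding $\one_{Z_t}$. Then $\varphi_t$ and $\sigma_t$ are invariant under this addition.

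Next we check \eqref{rhombus} for $|Z_t|=3$. Let $y,y'\in\widehat L^t$ be optimal for $a+\one_e$ and $a+\one_{e'}$, respectively. Some circuit $C$ conforming to $y-y'$ has entry $1$ at $e$. By Lemma~\ref{lem:trace}, its restriction to the coordinates of $a$ is $\one_e$. So $y-C$ is admissible for $a$, and $y'+C$ is admissible for $a+\one_e+\one_{e'}$. In each coordinate these two vectors lie between $y$ and $y'$ and have the same sum as they do. Separable convexity now gives \eqref{rhombus}. For $|Z_t|=1$, the same exchange between minimizers for $a+1$ and $a-1$ shows that $\varphi_t$ is convex.

\smallskip\noindent{\em The tables.}
We process the nodes from the leaves upwards. For every integer $a\in[-K,K]^{Z_t}$ and every $h\in\Gamma$, we store either nothing or a partial solution $X_t(a,h)$ with trace $a$ and residue $h$.

To compute it, try every set $J$ of fewer than $q$ children of $t$, and every choice of stored solutions $X_s(a_s,h_s)$ for $s\in J$. Solve the following block problem on $L_t$.
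\begin{itemize}
\item Prescribe $a$ on $Z_t$, and $a_s$ on $Z_s$ for $s\in J$.
\item Give the joint of every other child $s$ the functions $\varphi_s,\sigma_s$, restricted to $[-K,K]$ if the joint is a single element.
\item Give every original variable $i\in E_t$ the functions $f_i,\rho_i$.
\item Use the target $h-\sum_{s\in J}h_s$.
\end{itemize}
If the output $y$ has value below $\Lambda$, the default of each child $s\notin J$ for $y|_{Z_s}$ has exactly this trace. These defaults, the chosen stored solutions and $y$ then combine to a partial solution at $t$ with trace $a$ and residue $h$. Store the cheapest one found. The number of calls to Proposition~\ref{prop:block} is polynomial, so we may assume that all of them succeed.

\smallskip\noindent{\em Correctness.}
Let $z$ be an optimal solution. It is a conformal sum of at most $\|z\|_1\le K$ circuits. By Lemma~\ref{lem:glue} it has a lift $\hat z$ with entries in $[-K,K]$. At each node $t$, this lift induces a partial solution $z^t$ with some trace $a_t$ and residue $h_t$. We claim that $X_t(a_t,h_t)$ exists and costs no more than $z^t$.

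Assume the claim for the children of $t$. By (Z), there is a set $J$ of fewer than $q$ children with
\[
\sum_{s\in J}\big(h_s-\sigma_s(a_s)\big)=\sum_{s\text{ a child}}\big(h_s-\sigma_s(a_s)\big)\ .
\]
Thus $\sum_{s\notin J}\sigma_s(a_s)=\sum_{s\notin J}h_s$. It follows that $\hat z|_{E_t}$ is feasible for the block problem given by $J$ and the entries $X_s(a_s,h_s)$. Since $\varphi_s(a_s)\le\mathrm{cost}(z^s)$, its value is at most
\[
\mathrm{cost}(z^t)-\sum_{s\in J}\mathrm{cost}(z^s)\ <\ \Lambda\ .
\]
This call therefore produces a partial solution of cost at most $\mathrm{cost}(z^t)$, which proves the claim. At the root, the entry with residue $g$ is an optimal solution.
\end{proofof}

\section{Solving the Block Problem}\label{sec:block}

By Lemma~\ref{lem:degree}, the group constraint of the block problem has the form $Q\ne0$. Here $Q$ takes values in $\F_p$ and is a sum of terms that each depend on fewer than $q$ parts. For graphic and cographic blocks we use nothing else about this constraint.

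\subsection{Potentials: submodular minimization}

N\"agele, Sudakov and Zenklusen~\cite{NSuZ} minimize a submodular function under a cardinality constraint modulo a prime power by guessing a few elements. We use their algorithm, with an analysis that covers every constraint of bounded degree.

\begin{lemma}\label{lem:submod}
Fix $d$. Let $\DD\subseteq\{0,\dots,R\}^V$ be given by bounds on differences of coordinates, and let $\Phi\colon\DD\to\Z$ be submodular. Let $Q\colon\DD\to\F_p$ be a sum of functions of at most $d$ coordinates each. Given evaluation oracles, $\Phi$ can be minimized over $\{\pi\in\DD\mid Q(\pi)\neq0\}$ in time polynomial in $|V|$, $R$ and the length of the values of $\Phi$.
\end{lemma}
\begin{proof}
Scale $\Phi$ and add a linear function that breaks ties lexicographically. Then $\Phi$ is injective and still submodular. Let $\pi^*$ be the constrained minimizer. We show that there is a set $T$ of at most $2d$ coordinates such that $\pi^*$ minimizes $\Phi$ among all $\pi\in\DD$ agreeing with $\pi^*$ on $T$.

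This suffices. We try all $T$ and all values on $T$, minimize $\Phi$ in each case, and keep the best result with $Q\ne0$. In terms of the indicators $[\pi(v)\ge k]$, each case is submodular minimization over a ring family, which takes polynomial time~\cite{GLS}.

Let $\DD^-=\{\pi\in\DD\mid\pi\le\pi^*\}$. Call $\pi\in\DD^-$ {\em closed} if $\Phi(\pi)\le\Phi(\pi')$ for all $\pi'\in\DD^-$ with $\pi'\ge\pi$. For an integer vector $0\le\alpha\le\pi^*$, let $\cl(\alpha)$ minimize $\Phi$ over $\{\pi\in\DD^-\mid\pi\ge\alpha\}$. This vector is closed. If $\pi\ge\alpha$ is closed, then
\[
\Phi(\pi\wedge\cl(\alpha))\le\Phi(\pi)+\Phi(\cl(\alpha))-\Phi(\pi\vee\cl(\alpha))\le\Phi(\cl(\alpha))\ ,
\]
so $\cl(\alpha)\le\pi$. Thus, for closed $\pi$, we have $\alpha\le\pi$ if and only if $\cl(\alpha)\le\pi$.

Using $[\pi(v)=k]=[\pi(v)\ge k]-[\pi(v)\ge k+1]$, write $Q(\pi)=\sum_\alpha\kappa_\alpha[\alpha\le\pi]$, where each $\alpha\ge0$ has at most $d$ nonzero coordinates. For closed $\tau$, let $w(\tau)$ be the sum of $\kappa_\alpha$ over those $\alpha\le\pi^*$ with $\cl(\alpha)=\tau$. Then every closed $\pi$ satisfies
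\[
Q(\pi)=\sum_{\tau\le\pi,\ \tau\text{ closed}}w(\tau)\ .
\]
A closed $\pi\ne\pi^*$ is cheaper than $\pi^*$, so $Q(\pi)=0$. By induction upwards, $w$ vanishes on all closed vectors other than $\pi^*$. Hence $w(\pi^*)=Q(\pi^*)\ne0$, and $\pi^*=\cl(\alpha)$ for some $\alpha$ whose support $T^-$ has size at most $d$.

So $\pi^*$ minimizes $\Phi$ among the vectors below it that agree with it on $T^-$. Symmetrically, there is such a set $T^+$ for the vectors above it. If $\pi$ agrees with $\pi^*$ on $T=T^-\cup T^+$, then
\[
\Phi(\pi)+\Phi(\pi^*)\ge\Phi(\pi\wedge\pi^*)+\Phi(\pi\vee\pi^*)\ge2\Phi(\pi^*)\ ,
\]
as required.\qed
\end{proof}

\subsection{Circulations: determinants and a three-terminal network}

The next lemma adapts the determinant method for exact matching and exact flow problems~\cite{MVV,CGM}.

\begin{lemma}\label{lem:det}
Fix $d$. Consider a digraph whose lower capacities, upper capacities and costs are integers given in unary. Let $Q$ be an $\F_p$-valued function of the flow, given as a sum of tabulated terms that each depend on at most $d$ arcs. Then a cheapest integer circulation with $Q\neq0$ can be found in randomized polynomial time.
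\end{lemma}
\begin{proof}
Replace each arc by a forced flow equal to its lower capacity, together with parallel optional unit arcs. For a vertex $v$, let $n_v$ be the number of unit arcs leaving $v$, plus its forced outflow, minus its forced inflow. Conservation at $v$ says that the used entering unit arcs and the unused leaving ones number $n_v$ in total. We may assume $n_v\ge0$.

Form a bipartite multigraph with the unit arcs on one side and $n_v$ copies of each $v$ on the other. Join each unit arc to the copies of its head by {\em used} edges, which carry its cost. Join it to the copies of its tail by {\em unused} edges of cost zero. Every perfect matching $\mu$ gives a circulation, with the same cost up to a constant, and every circulation arises in this way. Take a variable $\xi_e$ for each edge and one more variable $t$, and put
\[
H=\sum_\mu\mathrm{sgn}(\mu)\,Q(\mu)\,t^{\mathrm{cost}(\mu)}\prod_{e\in\mu}\xi_e\ .
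\]
Different matchings give different monomials in the $\xi_e$. So the least exponent of $t$ in $H$ is the least cost of a matching with $Q\ne0$.

Substitute random elements of a sufficiently large extension of $\F_p$ for the $\xi_e$. By the Schwartz--Zippel lemma, this exponent survives with high probability. We compute $H$ one term of $Q$ at a time. For a term depending on a set $J$ of arcs, give each edge $e$ the weight $\xi_et^{\mathrm{cost}(e)}$, and multiply the used edges of each $a\in J$ by a new variable $s_a$. The determinant of the weighted biadjacency matrix is a Laurent polynomial in at most $d+1$ variables with polynomially bounded exponents. It can therefore be expanded in polynomial time. Each monomial in the $s_a$ specifies the flow on $J$, and we replace it by the value of the term at that flow.

This computes the optimal cost. To find a matching, delete edges one at a time whenever the optimal cost is unchanged.\qed
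\end{proof}

To apply the lemma we must express the cost of a triple joint by a network. Functions satisfying the inequalities below are, up to sign, the hives of Knutson and Tao~\cite{KT}. Speyer~\cite{Spe} showed that hives are tropicalizations of determinants. We need an explicit network with small integer costs, and we construct one directly.

\begin{lemma}\label{lem:hive}
Let $F\colon\Z_{\ge0}^2\to\Z$ satisfy, for all $i,j\ge0$,
\begin{align}
F(i+1,j+1)+F(i,j)&\ge F(i+1,j)+F(i,j+1)\ ,\label{h1}\\
F(i+2,j)+F(i,j+1)&\ge F(i+1,j)+F(i+1,j+1)\ ,\label{h2}\\
F(i,j+2)+F(i+1,j)&\ge F(i,j+1)+F(i+1,j+1)\ .\label{h3}
\end{align}
For each $k$ there is an explicit network $N_k$ of size $O(k^2)$, with one source and two sinks, with the following property. An integer flow can deliver $\alpha\ge0$ units to the first sink and $\beta\ge0$ to the second exactly when $\alpha+\beta\le k$, and its least cost is then $F(\alpha,\beta)-F(0,0)$.
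\end{lemma}
\begin{proof}
Put $d_1(i,j)=F(i,j)-F(i-1,j)$ and $d_2(i,j)=F(i,j)-F(i,j-1)$. Let
\[
m(i,j)=d_1(i,j)-d_1(i,j-1)=d_2(i,j)-d_2(i-1,j)\ ,
\]
which is nonnegative by \eqref{h1}.

The inner nodes of $N_k$ are the {\em cells} $(i,j)$ with $i,j\ge1$ whose {\em level} $i+j-1$ is at most $k$. A cell $v$ has capacity $1$ and cost $-m(v)$, implemented by splitting the node. Arcs of cost zero go from the source to every cell, and from $(i,j)$ to the cells $(i+1,j)$ and $(i,j+1)$. Each cell $v$ of level $k$ has an arc of cost $d_1(v)$ to the first sink and an arc of cost $d_2(v)$ to the second.

A flow is thus a family of paths with disjoint cells, all ending at level $k$. In particular $\alpha+\beta\le k$. For each arc $vv'$ between cells,
\begin{equation}\label{step}
d_1(v')-m(v')\ge d_1(v)\ ,\qquad d_2(v')-m(v')\ge d_2(v)\ .
\end{equation}
The first inequality is an equality if the arc increases $j$, and is \eqref{h2} otherwise. The second is an equality if the arc increases $i$, and is \eqref{h3} otherwise. We now fix $\alpha,\beta$ and use induction on $k$.

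Let $k=\alpha+\beta$. All cells of level $k$ are used. Since $m\ge0$, it is best to cover all cells, which we can do by taking the rows as paths. Adding \eqref{h2} and \eqref{h3} shows that $d_1-d_2$ is nondecreasing in $i$ along a level. So it is best to send the last cells with $i\le\alpha$ to the first sink. The other last cells are those with $j\le\beta$. No cell has both $i>\alpha$ and $j>\beta$. Telescoping along rows and columns therefore gives the cost
\begin{align*}
&\sum_{i=1}^{\alpha}d_1(i,\beta)+\sum_{j=1}^{\beta}d_2(\alpha,j)-\sum_{i=1}^{\alpha}\sum_{j=1}^{\beta}m(i,j)\\
&\qquad=\sum_{i=1}^{\alpha}d_1(i,0)+\sum_{j=1}^{\beta}d_2(\alpha,j)\ =\ F(\alpha,\beta)-F(0,0)\ .
\end{align*}
For larger $k$, extend the first $\alpha$ paths by increasing $j$ and the others by increasing $i$. They stay disjoint, and the cost is unchanged by the equality cases of \eqref{step}.

It remains to prove the lower bound for $k>\alpha+\beta$. Let $X$ and $Y$ be the sets of cells used by a flow at levels $k$ and $k-1$. The flow matches $Y$ into $X$. The arcs between these two levels form an undirected path with both ends at level $k$. Since $X$ is a proper subset of level $k$, it can be matched into level $k-1$. By the Mendelsohn--Dulmage theorem, some matching between $X$ and level $k-1$ covers both $X$ and $Y$.

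Delete level $k$, and send the partner of each $v\in X$ to the sink that $v$ used. If this partner is not in $Y$, feed it directly from the source. We obtain a flow in $N_{k-1}$ with the same $\alpha$ and $\beta$. By \eqref{step} and $m\ge0$, its cost is no larger.\qed
\end{proof}

\begin{proofof}{Proposition~\ref{prop:block}}
In a small block every part has at most one element. Dynamic programming over the parts solves the problem. A state consists of the partial sums of the at most five equations and the partial residue.

For a cographic block with vertex set $V$, put $R=K|V|$. Every tension with entries in $[-K,K]$ has a potential in $\{0,\dots,R\}^V$. This bound on the tension, the intervals and the prescribed values are all bounds on differences of potentials. They define a set $\DD$ as in Lemma~\ref{lem:submod}.

A free single arc contributes a convex function of a difference of potentials, which is submodular. A free triple joint $P$ is a star, with outer ends $v_1,v_2,v_3$. By invariance under $\one_P$, its functions $\varphi_P$ and $\sigma_P$ may be evaluated at $\pm(\pi(v_1),\pi(v_2),\pi(v_3))$, where the sign depends only on $P$. Inequality \eqref{rhombus} is the local criterion for submodularity on $\Z^P$, so this contribution is submodular as well. By Lemma~\ref{lem:degree}, we can apply Lemma~\ref{lem:submod} with $d=3q$.

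For a graphic block we build an instance of Lemma~\ref{lem:det}. Prescribed values become forced flows. Each free single arc is subdivided. One half records its flow. The other half is replaced by a forced flow, equal to the left end of the interval, and parallel unit arcs whose costs are the successive differences of $\varphi_P$.

Let $P$ be a free directed triangle with arcs $e_1=uv$, $e_2=wu$ and $e_3=vw$. By invariance we may normalize the flow on $e_3$ to zero. Put
\[
F(i,j)=\varphi_P(i-2K,\ 2K-j,\ 0)\ .
\]
Adding $\one_{e_1}$, $\one_{e_2}$ and $\one_{e_3}$ changes $(i,j)$ by $(1,0)$, $(0,-1)$ and $(-1,1)$, respectively. Hence the three cases of \eqref{rhombus} are \eqref{h1}--\eqref{h3}. Replace $P$ by forced flows of $2K$ from $v$ to $u$ and from $w$ to $u$, together with the network $N_{8K}$. Its source is $u$. Its sinks are joined to $v$ and $w$ by two arcs, which record $i$ and $j$. Every trace in $[-K,K]^P$ corresponds to some $0\le i,j\le4K$.

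By convexity and Lemma~\ref{lem:hive}, each circulation of the new digraph gives a vector of the block whose value is at most the cost of the circulation plus a fixed constant. Each feasible vector in $[-K,K]^{E_t}$ is represented, after normalization, with equality. Every $\sigma_P$ is a function of at most two recording arcs. So Lemmas~\ref{lem:degree} and~\ref{lem:det}, with $d=2q$, finish the proof.
\end{proofof}

\section{Strictly Modular Programs and Shifted Problems}\label{sec:app}

For an instance of \eqref{IP}, let $\omega$ be the largest absolute value of an $n\times n$ minor of $A$ with the row $c$ appended. This measures the size of the costs independently of unimodular changes of coordinates. If the minors of $A$ of all orders are bounded by $\Delta$, then $\omega\le n\Delta\max(1,\|c\|_\infty)$.

\begin{theorem}\label{thm:delta}
Fix a prime power $\Delta$. There are randomized algorithms for \eqref{IP} with $A$ strictly $\Delta$-modular that do the following.
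\begin{enumerate}
\item[(a)] Decide feasibility, and find a feasible solution if there is one, in polynomial time.
\item[(b)] Solve \eqref{IP} in time polynomial in the input length and $\omega$.
\item[(c)] Given $\varepsilon>0$ and an instance with finite optimum $\mathrm{OPT}$, find a feasible $x$ with
\[
cx\le\mathrm{OPT}+\varepsilon\,(\mathrm{OPT}-\mathrm{LP})
\]
in time polynomial in the input length and $1/\varepsilon$. Here $\mathrm{LP}$ is the value of the linear relaxation.
\end{enumerate}
\end{theorem}
\begin{proof}
The change of coordinates and the proximity argument are those of~\cite{NSaZ,NNSZ}. Let $B$ be a nonsingular $n\times n$ submatrix of $A$. The matrix $T=AB^{-1}$ contains the identity, and its maximal minors lie in $\{0,\pm1\}$. So it is totally unimodular. Put $y=Bx$ and $\Gamma=\Z^n/B\Z^n$. This group has order $\Delta$ and is computed from the Smith normal form of $B$. The problem becomes
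\[
\min\{cB^{-1}y\mid Ty+s=b,\ s\ge0,\ (y,s)\in\Z^{n+m},\ y=0\text{ in }\Gamma\}\ .
\]
By Cramer's rule, $\Delta\,cB^{-1}$ is an integer vector with entries bounded by $\omega$.

If the relaxation is infeasible we are done. If it is unbounded, the program is infeasible or unbounded, and solving it with $c=0$ tells which. Otherwise let $z^0$ be an integer optimum without the group constraint.

For a feasible $z$, write $z-z^0$ as a conformal sum of circuits. Adding any subfamily of them to $z^0$ satisfies the linear constraints, so each circuit has nonnegative cost. By (Z), fewer than $\Delta$ of them suffice to satisfy the group constraint. We may therefore restrict every variable to within $\Delta-1$ of its value in $z^0$. After scaling the costs by $\Delta$ and adding constants, Theorem~\ref{thm:main} applies with $W\le2\Delta\omega$. This proves (b), and (a) is the case $c=0$.

For (c), an optimal dual solution $\lambda\ge0$ gives $cx-\mathrm{LP}=\lambda s$. By complementary slackness, in the box above we have $s_i<\Delta$ whenever $\lambda_i>0$. Fix an optimal solution in the box. Guess the largest value $\theta=\lambda_i$ for which it has $s_i>0$, taking $\theta=0$ if there is none. Then $\theta\le\mathrm{OPT}-\mathrm{LP}$. Force $s_i=0$ whenever $\lambda_i>\theta$.

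If $\theta=0$, every remaining feasible solution is optimal. Otherwise give the remaining slacks the costs $\lfloor\lambda_im\Delta/(\varepsilon\theta)\rfloor$ and apply Theorem~\ref{thm:main}. The rounding loses at most $\varepsilon\theta/(m\Delta)$ per unit of a slack with $\lambda_i>0$, and so at most $\varepsilon\theta$ in total.\qed
\end{proof}

The functions $\rho_i$ in Theorem~\ref{thm:main} are arbitrary, so we can also impose congruences on the shift. For example, we can prescribe, modulo a fixed prime power, the number of elements used by at least two of the $r$ chosen solutions.

\begin{theorem}\label{thm:sco}
Fix a finite abelian $p$-group $\Gamma$. Let $S=\{s\in\{0,1\}^n\mid As=b\}$, with $A$ totally unimodular and $b$ integer. Let $c\in\Z^{n\times r}$ be shifted, and let $\gamma\in\Gamma^{n\times r}$ and $g\in\Gamma$ be arbitrary. Then
\[
\max\{c\,\overline x\mid x\in S^r,\ \gamma\,\overline x=g\}
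\]
is solvable in randomized time polynomial in the input length and $\|c\|_\infty$.
\end{theorem}
\begin{proof}
We use the reduction of~\cite{KOS,GHKO}. By the theorem of Baum and Trotter~\cite{BT}, the vectors of row sums of matrices in $S^r$ are exactly the integer vectors $y$ with $Ay=rb$ and $0\le y_i\le r$. A matrix with given row sums can be found in polynomial time. Row $i$ contributes $\sum_{j\le y_i}c_i^j$ to the objective, and this is concave in $y_i$. It contributes $\sum_{j\le y_i}\gamma_i^j$ to the constraint. Negating the objective and adding constants gives an instance of \eqref{GU} with $W\le2r\|c\|_\infty$.\qed
\end{proof}

It matters that the congruence is imposed on the solutions jointly.

\begin{proposition}\label{prop:hard}
Problem \eqref{SCO} is \NP-hard for $r=2$, shifted $c\in\{0,-1\}^{n\times2}$, and $S$ given by a totally unimodular system and one parity constraint.
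\end{proposition}
\begin{proof}
It is \NP-hard to decide whether a digraph has arc-disjoint paths from $s_1$ to $t_1$ and from $s_2$ to $t_2$~\cite{FHW}. Add vertices $s,t$ and arcs $ss_1,ss_2,t_1t,t_2t$. Let $S$ consist of the $0/1$ flows of value one from $s$ to $t$ that use an even number of the arcs $ss_1$ and $t_1t$. Each member of $S$ contains a path starting with $ss_i$ and ending with $t_it$ for the same $i$, and each such path is a member. With $c_e^1=0$ and $c_e^2=-1$ for all arcs $e$, the optimum is zero exactly when the two disjoint paths exist.\qed
\end{proof}

\section{Conclusions and open problems}

Each restriction in our results leaves a natural question.

\smallskip
\textbf{Other moduli. }
The decomposition and the dynamic program of Section~\ref{sec:main} work for every finite abelian group. To handle all $\Delta$, it would therefore suffice to solve the block problem for all such groups. The first case is $\Gamma=\Z_6$, where Lemma~\ref{lem:degree} is not available.

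\smallskip
\textbf{Large costs and determinism. }
Randomness and small costs are needed only in Lemma~\ref{lem:det}. Can either be avoided? A concrete test is to find a cheapest bipartite perfect matching, with costs in binary, whose number of red edges is prescribed modulo $3$.

\smallskip
\textbf{Parameterizing by $\Delta$. }
The degree of our running time grows with $\Delta$. Is feasibility fixed-parameter tractable for prime powers $\Delta$?

\smallskip
\textbf{Minors of several sizes. }
We rely on the fact that a strictly $\Delta$-modular matrix represents a regular matroid. This can fail when the nonzero maximal minors have different absolute values, and our method does not address that case.

\begin{thebibliography}{99}

\bibitem{AF} M.~Aprile and S.~Fiorini. Regular matroids have polynomial extension complexity. {\em Math. Oper. Res.} 47, 2022.

\bibitem{AFJ} M.~Aprile, S.~Fiorini, G.~Joret, S.~Kober, M.~T. Seweryn, S.~Weltge and Y.~Yuditsky. Integer programs with nearly totally unimodular matrices: the cographic case. In {\em SODA}, 2025.

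\bibitem{AWZ} S.~Artmann, R.~Weismantel and R.~Zenklusen. A strongly polynomial algorithm for bimodular integer linear programming. In {\em STOC}, 2017.

\bibitem{BT} S.~Baum and L.~E. Trotter. Integer rounding and polyhedral decomposition for totally unimodular systems. In {\em Optimization and Operations Research}. Springer, 1978.

\bibitem{CGM} P.~M. Camerini, G.~Galbiati and F.~Maffioli. Random pseudo-polynomial algorithms for exact matroid problems. {\em J. Algorithms} 13, 1992.

\bibitem{DK} M.~Dinitz and G.~Kortsarz. Matroid secretary for regular and decomposable matroids. {\em SIAM J. Comput.} 43, 2014.

\bibitem{FJWY} S.~Fiorini, G.~Joret, S.~Weltge and Y.~Yuditsky. Integer programs with bounded subdeterminants and two nonzeros per row. In {\em FOCS}, 2021.

\bibitem{FGLS} F.~V. Fomin, P.~A. Golovach, D.~Lokshtanov and S.~Saurabh. Spanning circuits in regular matroids. {\em ACM Trans. Algorithms} 15, 2019.

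\bibitem{FHW} S.~Fortune, J.~Hopcroft and J.~Wyllie. The directed subgraph homeomorphism problem. {\em Theoret. Comput. Sci.} 10, 1980.

\bibitem{GHKO} J.~Gajarsk\'y, P.~Hlin\v en\'y, M.~Kouteck\'y and S.~Onn. Parameterized shifted combinatorial optimization. arXiv:1702.06844, 2017.

\bibitem{GLS} M.~Gr\"otschel, L.~Lov\'asz and A.~Schrijver. {\em Geometric Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem{KOS} V.~Kaibel, S.~Onn and P.~Sarrabezolles. The unimodular intersection problem. {\em Oper. Res. Lett.} 43, 2015.

\bibitem{KT} A.~Knutson and T.~Tao. The honeycomb model of $GL_n(\mathbb C)$ tensor products I: proof of the saturation conjecture. {\em J. Amer. Math. Soc.} 12, 1999.

\bibitem{LO} A.~Levin and S.~Onn. Shifted matroid optimization. arXiv:1507.00447, 2015.

\bibitem{McF} C.~McFarland. Totally $\Delta$-modular tree decompositions of graphic matrices for integer programming. arXiv:2602.01499, 2026.

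\bibitem{MVV} K.~Mulmuley, U.~V. Vazirani and V.~V. Vazirani. Matching is as easy as matrix inversion. {\em Combinatorica} 7, 1987.

\bibitem{NNSZ} M.~N\"agele, C.~N\"obel, R.~Santiago and R.~Zenklusen. Advances on strictly $\Delta$-modular IPs. In {\em IPCO}, 2023.

\bibitem{NSaZ} M.~N\"agele, R.~Santiago and R.~Zenklusen. Congruency-constrained TU problems beyond the bimodular case. In {\em SODA}, 2022.

\bibitem{NSuZ} M.~N\"agele, B.~Sudakov and R.~Zenklusen. Submodular minimization under congruency constraints. {\em Combinatorica} 39, 2019.

\bibitem{Ols} J.~E. Olson. A combinatorial problem on finite abelian groups, I. {\em J. Number Theory} 1, 1969.

\bibitem{Oxl} J.~Oxley. {\em Matroid Theory}. Second edition, Oxford University Press, 2011.

\bibitem{Sey} P.~D. Seymour. Decomposition of regular matroids. {\em J. Combin. Theory Ser. B} 28, 1980.

\bibitem{Spe} D.~E. Speyer. Horn's problem, Vinnikov curves, and the hive cone. {\em Duke Math. J.} 127, 2005.

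\bibitem{Tut} W.~T. Tutte. Lectures on matroids. {\em J. Res. Nat. Bur. Standards Sect. B} 69, 1965.

\end{thebibliography}

\end{document}
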